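# Learning gapped ground states and clustering Gibbs states from a few copies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rouzé and Stilck França showed that all quasi-local properties of a Gibbs state can be learned from polylogarithmically many copies if the state satisfies a transportation cost inequality. They conjectured that this extends to states with decaying correlations, including gapped ground states in more than one dimension. We prove learning guarantees for two such classes without a transportation cost inequality: unique gapped ground states, and Gibbs states at any fixed temperature whose correlations decay exponentially. The Hamiltonian is unknown, and nothing is assumed about nearby Hamiltonians. In every lattice dimension, all $k$-qubit marginals can be learned to trace distance $\epsilon$ from $\mathrm{poly}(k,\log\epsilon^{-1})\,\epsilon^{-2}\log n$ copies. In one and two dimensions, the whole state can be learned to Wasserstein distance $\epsilon n$ from $\mathrm{poly}(\epsilon^{-1})$ copies, independently of the number of qubits $n$. For two-dimensional ground states, this last statement uses the recently announced area law. The main structural result is that $k$-qubit marginals of these states have descriptions of $\mathrm{poly}(k)$ bits, in any dimension and at any system size.

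## 1 Introduction

A general state of $n$ qubits cannot be learned from fewer than exponentially many copies. The cost drops if we ask only for local information. Classical shadows and overlapping tomography [2, 3] recover all $k$-qubit marginals of any state from a number of copies logarithmic in $n$. However, that number is exponential in $k$.

Rouzé and Stilck França [1] showed that structure can remove the second exponential. For Gibbs states satisfying a transportation cost (TC) inequality, they learn all extensive quasi-local observables with a sample complexity polylogarithmic in $n$ and polynomial in the locality. They also treat outputs of shallow circuits. Onorati, Rouzé, Stilck França and Watson [4] replaced TC by a continuity bound in the parameters of the Hamiltonian, which holds when correlations decay throughout the parameter family. Combined with Hamiltonian learning [5], this covers such families at any temperature.

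Both approaches need stability: a small error per site in the Hamiltonian must cause a small error per site in the state. Decay of correlations in the target state does not provide this, and neither does a spectral gap. For general gapped ground states, the available guarantee uses $\mathrm{poly}(n)$ copies [6]. Guarantees for arbitrary states in a local Wasserstein distance [7] penalize locality exponentially. This leads to our question: *is a gap, or decay of correlations in the target state alone, enough for a sample complexity that is logarithmic in system size and polynomial in the locality?*

We show that it is, in every dimension. In one and two dimensions we also obtain the Wasserstein guarantee of [1], with no dependence on system size. Table 1 compares the results.

| Method | States | What is learned | Copies |
|---|---|---|---|
| Shadows [2, 3] | arbitrary | all $k$-qubit marginals | $e^{O(k)}\epsilon^{-2}\log n$ |
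| [6] | gapped ground states | state, in trace distance | $\mathrm{poly}(n,\epsilon^{-1})$ |
| [1] | Gibbs with TC | state, in $W_1$ | $\mathrm{poly}(\log n,\epsilon^{-1})$ |
| [4] with [5] | Gibbs, whole family clusters | state, in $W_1$ | $\mathrm{polylog}(n)\,\tilde O(\epsilon^{-2})$ |
| Theorem 1.2 | gapped or clustering Gibbs, any $D$ | all $k$-qubit marginals | $\mathrm{poly}(k)\,\tilde O(\epsilon^{-2})\log n$ |
| Theorem 1.3 | gapped or clustering Gibbs, $D\le2$ | state, in $W_1$ | $\mathrm{poly}(\epsilon^{-1})$ |

*Table 1: Sample complexities at constant failure probability.*

### 1.1 Gapped and clustering states

We place $n=L^D$ qubits on $\Lambda=\{1,\dots,L\}^D$ and measure distances in the sup norm. Fix a range $r_0$, and let $E_a$ run over the nonidentity Pauli strings whose support has diameter at most $r_0$. The Hamiltonians are

$$H=\sum_a\lambda_aE_a,\qquad |\lambda_a|\le1 .$$

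For disjoint regions $A,F$, let

$$\alpha_\rho(A,F)=\sup_{\|X\|,\|Y\|\le1}\big|\operatorname{tr}[(\rho_{AF}-\rho_A\otimes\rho_F)(X\otimes Y)]\big| .$$

A state *clusters* with constants $K\ge1$ and $\xi>0$ if

$$\alpha_\rho(A,F)\le K|A|\,e^{-\operatorname{dist}(A,F)/\xi}\qquad\text{for all disjoint }A,F.\tag{1}$$

This is the form of decay used in [4]. Throughout, $\mathcal C$ denotes either of the following classes.

- **Gapped ground states:** $\rho=|\psi\rangle\langle\psi|$, where $\psi$ is the unique ground state of some $H$ with spectral gap at least $\gamma$.
- **Clustering Gibbs states:** $\rho=e^{-\beta H}/\operatorname{tr}e^{-\beta H}$ for some $H$, and $\rho$ satisfies (1).

Gapped ground states satisfy (1) with $K,\xi$ depending only on $D,r_0,\gamma$ [8, 9]. We do not assume frustration-freeness, translation invariance, a gap on subregions, or a gapped path to a product state. The learner knows $D$, $r_0$ and the parameters of the class, namely $\gamma$ or $(\beta,K,\xi)$. Constants $C,c>0$ depend only on these and may change from line to line.

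The Gibbs class contains states outside the reach of stability arguments. The low-temperature two-dimensional Ising ferromagnet with plus boundary fields clusters, by the standard contour expansion. Reversing the boundary fields changes $O(\sqrt n)$ coefficients and costs $O(\sqrt n)$ in relative entropy, yet it changes the magnetization by order $n$. Thus both TC with an inverse polylogarithmic constant and the continuity bound of [4] fail for this state.

### 1.2 Lipschitz observables

The quantum Wasserstein norm [10] of a traceless Hermitian operator is

$$\|X\|_{W_1}=\tfrac12\min\Big\{\sum_{i\in\Lambda}\|X_i\|_1:\ X=\sum_iX_i,\ X_i=X_i^\dagger,\ \operatorname{tr}_iX_i=0\Big\}.$$

Its dual is the Lipschitz constant $\|O\|_{L}=2\max_i\min_{O'}\|O-O'\|$, where $O'$ acts trivially on site $i$. Hence $\|\rho-\hat\rho\|_{W_1}\le\epsilon n$ gives

$$|\operatorname{tr}[O(\rho-\hat\rho)]|\le\epsilon n\|O\|_L\qquad\text{for every observable }O.$$

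Up to normalization, this is the guarantee of [1]. It covers Lipschitz observables that are not sums of few-body terms, so it does not follow from knowledge of marginals alone.

### 1.3 Covering numbers of marginals

Rather than estimate $H$, we show that the class has few possible marginals. An $\epsilon$-net of a set of states is a list of states that comes within trace norm $\epsilon$ of each of them. We write

$$\kappa=k+\log(1/\epsilon),\qquad p=D^2+D+2 .$$

**Theorem 1.1 (Short descriptions of marginals).** *Let $A\subseteq\Lambda$ have $k$ sites and let $0<\epsilon<1/2$. Then $\{\rho_A:\rho\in\mathcal C\}$ has an $\epsilon$-net of size at most $\exp(C\kappa^{p})$. For gapped ground states, $p$ can be replaced by $D+2$.*

For general states the smallest net is doubly exponential in $k$. An area law would not by itself give short descriptions [11], and we do not use one here.

Counting the parameters of $H$ near $A$ is also not enough, because distant terms can select among different phases. We show that, once the nearby terms are given, a measurement on a *single copy* of a neighbourhood of $A$ identifies $\rho_A$. The number of phases is then at most twice the dimension of that neighbourhood.

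### 1.4 Combining covering numbers with decoupling

Quantum hypothesis selection [12] turns Theorem 1.1 into a protocol.

**Theorem 1.2 (Learning all $k$-qubit marginals).** *For every $D$ there is an exponent $q$, depending only on $D$, with the following property. Let $\rho\in\mathcal C$, $k\ge1$ and $0<\epsilon,\delta<1/2$. From*

$$C\,\big(k+\log\epsilon^{-1}\big)^{q}\,\epsilon^{-2}\log(n/\delta)$$

*copies of $\rho$ one can obtain states $\hat\rho_S$ such that, with probability at least $1-\delta$,*

$$\|\rho_S-\hat\rho_S\|_1\le\epsilon\qquad\text{for all }S\subseteq\Lambda\text{ with }|S|\le k .$$

The sets $S$ need not be connected. In particular, every sum $\sum_iO_i$ of $k$-local terms is estimated to within $\epsilon\sum_i\|O_i\|$. The factor $\epsilon^{-2}\log n$ is needed already for product states, as it is for estimating the biases of $n$ coins.

To reach all Lipschitz observables, we show that in one and two dimensions a cube decouples from everything outside a concentric cube that is larger by a constant factor. Cubes of one size with such margins cover only a constant fraction of the lattice. The holes of a Sierpiński carpet cover almost all of it, and they can be decoupled one at a time, starting from the smallest.

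**Theorem 1.3 (Learning in Wasserstein distance).** *Let $D\le2$. There is an exponent $q'$, depending only on $D$, $r_0$ and the parameters of the class, with the following property. Let $\rho\in\mathcal C$ and $0<\epsilon,\delta<1/2$. From $C\epsilon^{-q'}\log(1/\delta)$ copies of $\rho$ one can obtain a state $\hat\rho$ such that*

$$\|\rho-\hat\rho\|_{W_1}\le\epsilon n$$

*with probability at least $1-\delta$. The state $\hat\rho$ is a tensor product over blocks of $\mathrm{poly}(\epsilon^{-1})$ qubits.*

For ground states with $D=2$, the proof uses the area law of the preprint [13], stated in Section C. Nothing else in this paper depends on it. Without it, the same proof covers every gapped ground state whose entropy on $\ell\times\ell$ squares is at most $C_0\ell$, with constants that also depend on $C_0$.

## 2 Conclusion

A gap, or decay of correlations in a single Gibbs state, suffices for learning with logarithmic dependence on system size and polynomial dependence on locality. This gives the learning consequence conjectured in [1] for all few-body observables in every dimension, and for all Lipschitz observables in two dimensions. We bypass the conjectured TC inequality rather than prove it.

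Our bounds concern the number of copies only. The exponents are large, the measurements act jointly on several copies of a small region, and we do not claim a running time polynomial in $k$ or $1/\epsilon$. Where [1, 4] apply, they use simpler measurements and have a better dependence on $\epsilon$ in Wasserstein distance. If single-qubit measurements are required, ordinary tomography of the blocks in Theorem 1.3 uses $e^{\mathrm{poly}(1/\epsilon)}\log(1/\delta)$ copies, which is still independent of $n$.

Theorem 1.3 remains open for $D\ge3$. There, our proof applies to the states in $\mathcal C$ that satisfy the decoupling condition (9) below. By the $W_1$ continuity of entropy [14], this condition forces a pure state to have sub-volume entanglement on the blocks, on average. We do not know how to derive that from a gap alone.

## 3 Methods

### 3.1 Summary of the procedure and contributions

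**Input.** The lattice, the parameters of the class, $\epsilon$, $\delta$ and, for Theorem 1.2, $k$.

**Step 1.** Choose disjoint blocks. For Theorem 1.2, use in turn $2^D$ shifted tilings by cubes of side $O(\kappa^2)$. For Theorem 1.3, use the holes of a Sierpiński carpet.

**Step 2.** For each block, list the net of Theorem 1.1. This uses no copies.

**Step 3.** Run hypothesis selection on all blocks at once, using the same copies.

**Output.** Tensor products of the selected states, or of their marginals.

**Relation to earlier techniques.** Single-copy tomography with a *known* Hamiltonian was introduced for ground states by Farhi et al. [15]. Thermal versions are due to Chen and Gilyén [16] and to Chen [17], who repeatedly measures and recovers the state and also derives constraints on the possible marginals. Lemma A.3 adapts that idea, using the recovery map of Chen and Rouzé [18]. The Gaussian filter in Lemma A.2 is the usual one from [8], and Lemma A.1 is Nayak's dimension bound [19]. We use single-copy tomography only to count marginals. The learner never performs it, and so never needs to know $H$. Nets have previously been used to learn entire Gibbs states from $\mathrm{poly}(n)$ copies [20].

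Deducing decoupling from clustering and small Schmidt rank goes back to Brandão and Horodecki [21]. Lemma C.1 is a simple form of known concentration bounds for the entanglement spectrum [22, 13]. Lemma C.2 is related to thermal rank bounds [23] and to results for chains and high temperatures [24]. Replacing blocks one at a time is a classical device of Ornstein theory [25]. Ordered families of separated regions, and sharper decoupling estimates for ground states, also appear in [13].

---

# Supplemental Material

Section A proves Theorem 1.1, and Section B deduces Theorem 1.2. Section C establishes decoupling in one and two dimensions. Section D combines these results to prove Theorem 1.3.

We first fix notation. Let $A^{+r}$ be the set of sites of $\Lambda$ within distance $r$ of $A$, so that $|A^{+r}|\le(2r+1)^D|A|$. Let $H_N$ be the sum of the terms of $H$ supported in $N$. Fix an integer $g=g(D,r_0)$ such that each site lies in the support of at most $g$ strings $E_a$, and each string overlaps at most $g$ strings. A string *crosses* $A$ if its support meets both $A$ and its complement. We write $m_A$ for the number of such strings.

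We use two elementary bounds. First, let $\Delta=\rho_{AF}-\rho_A\otimes\rho_F$ and let $\Pi$ be a projector of rank $r$ on $A$. In an orthonormal basis of its range, each block $\langle i|\Delta|j\rangle$ has trace norm at most $\alpha_\rho(A,F)$. Hence

$$\|\Pi\Delta\Pi\|_1\le r^2\alpha_\rho(A,F),\qquad\|\Delta\|_1\le4^{|A|}\alpha_\rho(A,F).\tag{2}$$

Second, let $|A|=k$ and put $x_P=\operatorname{tr}[\rho P]$ for each Pauli string $P$ on $A$. For any estimates $\hat x_P$, comparison with the Hilbert–Schmidt norm gives

$$\Big\|\rho_A-2^{-k}\sum_P\hat x_PP\Big\|_1\le\Big(\sum_P|x_P-\hat x_P|^2\Big)^{1/2}.\tag{3}$$

## A Covering numbers for marginals

Fix $A$ with $|A|=k$, and fix $0<\epsilon<1/2$.

### A.1 Probes and rounding

A *probe* on a region $N\supseteq A$ is a measurement on one copy of $N$ whose outcomes are labelled by matrices on $A$. It *succeeds* on $\rho$ if, with probability at least $1/2$, its outcome is within trace norm $\epsilon/2$ of $\rho_A$.

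**Lemma A.1.** *The marginals on $A$ of all states on which a given probe succeeds have an $\epsilon$-net of size at most $2^{|N|+1}$.*

*Proof.* Take such states $\rho^{(1)},\dots,\rho^{(M)}$ whose marginals on $A$ are pairwise more than $\epsilon$ apart. Let $F_j$ be the measurement operator on $N$ for the event that the outcome is within $\epsilon/2$ of $\rho^{(j)}_A$. These events are disjoint, so $\sum_jF_j\le I_N$. Moreover, $\operatorname{tr}F_j\ge\operatorname{tr}[F_j\rho^{(j)}_N]\ge1/2$. Taking traces gives $M\le2^{|N|+1}$. A maximal family of this kind is an $\epsilon$-net. ∎

Given $N$ and $0<\vartheta\le1$, let $\tilde H_N$ be obtained from $H_N$ by rounding each coefficient towards zero to a multiple of $\vartheta$. Then

$$\|H_N-\tilde H_N\|\le g|N|\vartheta,\qquad\#\{\text{possible }\tilde H_N\}\le(3/\vartheta)^{g|N|}.\tag{4}$$

In the next two lemmas, $N$ and $\vartheta$ depend on $A$, $\epsilon$ and the class, but not on the state.

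### A.2 Probes for gapped ground states

We use the Lieb–Robinson bound in the following standard form [9]. There are constants $c_0,v,\mu>0$ such that, for $P$ supported on $A$ with $\|P\|\le1$ and for $N=A^{+R}$,

$$\|e^{itH}Pe^{-itH}-e^{itH_N}Pe^{-itH_N}\|\le c_0k\,e^{v|t|-\mu R}.\tag{5}$$

**Lemma A.2.** *There are $N$ with $|N|\le C\kappa^{D+1}$ and $\vartheta\ge e^{-C\kappa}$ such that the following holds. To each $\tilde H_N$ one can assign a probe on $N$ that succeeds on every gapped ground state whose Hamiltonian rounds to $\tilde H_N$.*

*Proof.* Let $N=A^{+R}$, with $R$ chosen below. Let $\varphi$ be the centred Gaussian density of variance $\tau^2=\mu R/v^2$. For each Pauli string $P$ on $A$, define the Hermitian operator

$$G_P=\int\varphi(t)\,e^{it\tilde H_N}Pe^{-it\tilde H_N}\,dt .$$

It is supported on $N$ and depends on $H$ only through $\tilde H_N$.

*The ground state is almost an eigenvector of $G_P$.* Let $E_0$ be the ground energy. With $H$ in place of $\tilde H_N$, the integral maps $\psi$ to $e^{-\tau^2(H-E_0)^2/2}P\psi$. By the gap, this vector is within $e^{-\tau^2\gamma^2/2}$ of $x_P\psi$. By (5), replacing $H$ by $H_N$ changes the integral by at most

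$$2c_0k\,e^{v^2\tau^2/2-\mu R}=2c_0k\,e^{-\mu R/2}.$$

By Duhamel's formula and (4), replacing $H_N$ by $\tilde H_N$ changes it by at most $2\tau g|N|\vartheta$. Therefore

$$\|(G_P-x_P)\psi\|\le\zeta:=Cke^{-cR}+C\sqrt R\,|N|\vartheta .$$

Put $\eta=2^{-k-1}\epsilon$. We can choose first $R=O(\kappa)$ and then $\vartheta=e^{-O(\kappa)}$ so that $\zeta\le4^{-k-1}\eta$. This gives $|N|\le C\kappa^{D+1}$.

*All the $G_P$ can be read from one copy.* For $j\in\mathbb Z$ and $0\le\theta<1$, define the pointer state

$$\chi\big(\eta(j+\theta)\big)=\cos(\pi\theta/2)\,|j\rangle+\sin(\pi\theta/2)\,|j+1\rangle .$$

The map $x\mapsto\chi(x)$ is Lipschitz with constant $\pi/(2\eta)$. Measuring $\chi(x)$ in the basis $\{|j\rangle\}$ always gives $|\eta j-x|<\eta$.

Write the spectral decomposition as $G_P=\sum_xx\,\Pi_x$, and define the isometry $V_P=\sum_x\Pi_x\otimes\chi(x)$. Then

$$\|V_P\psi-\psi\otimes\chi(x_P)\|^2=\sum_x\|\Pi_x\psi\|^2\,\|\chi(x)-\chi(x_P)\|^2\le\Big(\frac{\pi\zeta}{2\eta}\Big)^2 .$$

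Apply all $4^k$ isometries in a fixed order, each with its own pointer. Isometries preserve distances, so the errors add. The resulting vector is within $4^k\pi\zeta/(2\eta)\le1/2$ of $\psi\otimes\bigotimes_P\chi(x_P)$.

Measure the pointers, obtaining integers $j_P$, and set $\hat x_P=\eta j_P$. With probability at least $3/4$, all errors are below $\eta$. By (3), the resulting estimate of $\rho_A$ then has error at most $2^k\eta=\epsilon/2$. ∎

### A.3 Probes for clustering Gibbs states

We use the local Markov property of Chen and Rouzé [18, Theorem III.1 and Corollary III.1], written in terms of lattice distance.

> Let $\sigma$ be the Gibbs state of any Hamiltonian of our form at inverse temperature $\beta$. For every region $B$ and every $R\ge C$, there is a channel $\mathcal R$ acting on $B^{+R}$ that begins by discarding $B$ and satisfies
> $$\|\mathcal R(\sigma)-\sigma\|_1\le Ce^{C|B|-cR}.\tag{6}$$
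> The channel depends on the Hamiltonian only through its terms in $B^{+R}$.

Their channel replaces $B$ by the maximally mixed state and then applies a time-averaged Lindbladian evolution built from the truncated Hamiltonian. No decay of correlations is needed for (6).

We also need a perturbation bound. For the Gibbs states $\rho,\tilde\rho$ of $H,\tilde H$, Pinsker's inequality gives

$$\|\rho-\tilde\rho\|_1^2\le D(\rho\|\tilde\rho)+D(\tilde\rho\|\rho)=\beta\operatorname{tr}[(\tilde H-H)(\rho-\tilde\rho)].$$

Hence

$$\|\rho-\tilde\rho\|_1\le\beta\|H-\tilde H\|.\tag{7}$$

**Lemma A.3.** *There are $N$ with $|N|\le C\kappa^{D^2+D+1}$ and $\vartheta\ge e^{-C\kappa}$ such that the following holds. To each $\tilde H_N$ one can assign a probe on $N$ that succeeds on every clustering Gibbs state whose Hamiltonian rounds to $\tilde H_N$.*

*Proof.* Let $T_0=\lceil16\cdot4^k\epsilon^{-2}\rceil$ and $T=4^kT_0$, so that $\log T=O(\kappa)$. Given $T$ copies of $\rho_A$, measure each Pauli string on $T_0$ of them. The expected sum of squared errors is at most $\epsilon^2/16$. By Markov's inequality and (3), this estimates $\rho_A$ to within $\epsilon/2$ with probability at least $3/4$. It remains to extract $T$ approximate copies of $\rho_A$ from one copy of $\rho$.

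Let $B=A^{+s}$ and $N=B^{+R}$, with $s$ and $R$ chosen below. Put $\tilde H=H-H_N+\tilde H_N$, and let $\mathcal R$ be the channel of (6) for $\tilde H$. It depends only on $\tilde H_N$. Applying (6) to the Gibbs state of $\tilde H$, and then (4) and (7), gives

$$\|\mathcal R(\rho)-\rho\|_1\le Ce^{C|B|-cR}+2\beta g|N|\vartheta .$$

Let $\mathcal E$ be the channel that swaps $A$ into a fresh register and then applies $\mathcal R$. Since $\mathcal R$ discards $B$, the output $\mathcal E(\rho)$ depends only on the marginal of $\rho$ on $A\cup B^c$. By (1) and (2), that marginal is within $4^kKke^{-s/\xi}$ of $\rho_A\otimes\rho_{B^c}$. Therefore

$$\|\mathcal E(\rho)-\rho_A\otimes\rho\|_1\le4^kKk\,e^{-s/\xi}+Ce^{C|B|-cR}+2\beta g|N|\vartheta .\tag{8}$$

Only the clustering of $\rho$ itself has been used.

Choose $s=O(\kappa)$, which gives $|B|=O(\kappa^{D+1})$. Next choose $R=O(\kappa^{D+1})$, which gives $|N|\le k\,(2s+2R+1)^D=O(\kappa^{D^2+D+1})$. Finally choose $\vartheta=e^{-O(\kappa)}$. With suitable constants, each term in (8) is at most $1/(12T)$.

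Apply $\mathcal E$ a total of $T$ times, each time with a new register. By contractivity and the triangle inequality, the output is within trace norm $1/4$ of $\rho_A^{\otimes T}\otimes\rho$. The Pauli measurements above then succeed with probability at least $3/4-1/8>1/2$. The whole procedure is a measurement on $N$. ∎

### A.4 Proof of Theorem 1.1

Take the union, over all $\tilde H_N$, of the nets that Lemma A.1 gives for the probes of Lemma A.2 or A.3. This union covers $\{\rho_A:\rho\in\mathcal C\}$. By (4), the logarithm of its size is at most

$$g|N|\log(3/\vartheta)+(|N|+1)\log2\le C\kappa|N| .$$

The bounds on $|N|$ give the exponents $D+2$ and $D^2+D+2$. ∎

## B Learning marginals

We use the following consequence of [12, Theorem 1.5].

> Given $M\ge2$ known states and copies of an unknown state $\omega$, let $\eta$ be the trace-norm distance from $\omega$ to the nearest known state. For $0<\epsilon'<1/2$, one can select a known state within $3.01\,\eta+\epsilon'$ of $\omega$, with probability at least $3/4$, from $O\big(\log^3(M)\log^2(1/\epsilon')/\epsilon'^2\big)$ copies.

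**Proposition B.1 (Learning one region).** *Let $\rho\in\mathcal C$, $|A|\le k$ and $0<\epsilon,\delta<1/2$. From $C\kappa^{3p+2}\epsilon^{-2}\log(1/\delta)$ copies of $\rho_A$ one can obtain a state within trace norm $\epsilon$ of $\rho_A$, with probability at least $1-\delta$.*

*Proof.* Apply hypothesis selection with $\epsilon'=\epsilon/10$ to an $(\epsilon/20)$-net from Theorem 1.1. This uses $C\kappa^{3p+2}\epsilon^{-2}$ copies and has error at most $\epsilon/3$ with probability at least $3/4$.

Repeat $O(\log(1/\delta))$ times. With probability at least $1-\delta$, more than half of the results have error at most $\epsilon/3$. In that event some result lies within $2\epsilon/3$ of more than half of the results, and any such result has error at most $\epsilon$. Output one of them. ∎

Measurements on disjoint regions commute. Proposition B.1 can therefore be run on any number of disjoint regions with the same copies of $\rho$, and the guarantee for each region is unchanged.

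*Proof of Theorem 1.2.* Put

$$h=\lceil\xi\log(2Kk4^k/\epsilon)\rceil=O(\kappa),\qquad\ell=kh .$$

Consider the $2^D$ tilings of $\mathbb Z^D$ by cubes of side $2\ell$, shifted by the vectors in $\{0,\ell\}^D$, and intersect the cubes with $\Lambda$. Every set of diameter less than $\ell$ lies in a cube of one of these tilings.

For each tiling in turn, learn all its cubes to accuracy $\epsilon/(2k)$, each with failure probability $\delta/(2^Dn)$. All estimates are then accurate with probability at least $1-\delta$. Each cube has $O(\kappa^{2D})$ sites, so the total number of copies is at most

$$C\kappa^{2D(3p+2)+2}\,\epsilon^{-2}\log(n/\delta).$$

Now let $|S|\le k$. Join two sites of $S$ if their distance is at most $h$, and let $S_1,\dots,S_t$ be the connected components. Different components are more than $h$ apart. Splitting them off one at a time and using (1) and (2),

$$\Big\|\rho_S-\bigotimes_i\rho_{S_i}\Big\|_1\le Kk4^ke^{-h/\xi}\le\epsilon/2 .$$

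Each $S_i$ has diameter less than $\ell$, so one of the learned cubes supplies an estimate of $\rho_{S_i}$ with error at most $\epsilon/(2k)$. Let $\hat\rho_S$ be the tensor product of these $t\le k$ estimates. Its error is at most $\epsilon$. ∎

## C Decoupling in one and two dimensions

Let $b\ge3$ be an odd integer. For a cube $Q$ of side $\ell$, let $Q^*$ be the concentric cube of side $b\ell$. We say that $\rho$ *decouples* with constants $(b,C_1)$, where $C_1\ge1$, if for all $\ell$ and all such cubes with $Q^*\subseteq\Lambda$,

$$\|\rho_{QF}-\rho_Q\otimes\rho_F\|_1\le C_1\ell^{-1/2},\qquad F=\Lambda\setminus Q^* .\tag{9}$$

The second bound in (2) loses a factor exponential in the volume of $Q$. To prove (9) in two dimensions, we must replace volume by boundary.

### C.1 Gapped ground states

We use the area law [13, Theorem 1.1], specialized to our Hamiltonians by grouping Pauli strings with the same support.

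> If $D=2$, there is a constant $C$, depending only on $r_0$ and $\gamma$, such that every unique ground state with gap at least $\gamma$ satisfies $S(\rho_A)\le C|\partial A|$ for all $A\subseteq\Lambda$.

Here $S$ is the von Neumann entropy, and $\partial A$ is the set of lattice edges between $A$ and $\Lambda\setminus A$. We also need to control fluctuations around the entropy.

**Lemma C.1.** *Let $w_i$ be the nonzero eigenvalues of the marginal $\rho_A$ of a gapped ground state, and put $f_i=-\log w_i$. Then*

$$\sum_iw_i\,(f_i-S(\rho_A))^2\le4m_A/\gamma .$$

*Proof.* Write the Schmidt decomposition as $\psi=\sum_i\sqrt{w_i}\,|i,i'\rangle$, and put $M_{ij}=\langle i,i'|(H-E_0)|j,j'\rangle$. The vector

$$\phi=\sum_i\sqrt{w_i}\,(f_i-S(\rho_A))\,|i,i'\rangle$$

is orthogonal to $\psi$, and $\|\phi\|^2$ is the quantity to be bounded. Since $(H-E_0)\psi=0$, we have $\sum_jM_{ij}\sqrt{w_j}=0$ and $\sum_i\sqrt{w_i}M_{ij}=0$. Hence

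$$\gamma\|\phi\|^2\le\langle\phi|(H-E_0)|\phi\rangle=-\tfrac12\sum_{i\ne j}\sqrt{w_iw_j}\,(f_i-f_j)^2M_{ij}.$$

For $i\ne j$, only crossing strings contribute to $M_{ij}$. A crossing string $X\otimes Y$ contributes at most $|X_{ij}||Y_{i'j'}|$ in modulus. By Cauchy–Schwarz, every row sum and column sum of these numbers is at most 1. Also,

$$w_i+w_j=2\sqrt{w_iw_j}\cosh\tfrac{f_i-f_j}{2}\ge\tfrac14\sqrt{w_iw_j}\,(f_i-f_j)^2 .$$

Each crossing string therefore contributes at most $2\sum_{i,j}(w_i+w_j)|X_{ij}||Y_{i'j'}|\le4$. ∎

### C.2 Gibbs states

The next lemma holds in every dimension and at every temperature.

**Lemma C.2.** *For the Gibbs state $\rho$ of any Hamiltonian of our form, and for disjoint $A,F$,*

$$\|\rho_{AF}-\rho_A\otimes\rho_F\|_1\le e^{C(m_A+1)}\,\alpha_\rho(A,F)^{1/2},$$

*where $C$ depends only on $\beta$ and $g$.*

*Proof.* Write $m=m_A$ and $H=H_0+V$, where $V$ contains the terms that cross $A$. Let $\nu=\lceil32g\,4^{g+1}\beta\rceil$ and $\tau=\beta/\nu$.

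*Step 1: one short time step.* The operator $W=e^{-\tau H}e^{\tau H_0}$ solves $dW/d\tau=\mathcal L(W)$, where $\mathcal L(X)=-VX-[H_0,X]$. Hence

$$W=\sum_{j\ge0}\frac{\tau^j}{j!}\mathcal L^j(I).$$

Expand $\mathcal L^j(I)$ over sequences of strings $E_{a_1},\dots,E_{a_j}$. Each sequence contributes a multiple of $E_{a_j}\cdots E_{a_1}$, with coefficient of modulus at most $2^j$. The contribution vanishes unless every string either crosses $A$ or overlaps an earlier one. The number of remaining sequences is at most

$$\prod_{i=0}^{j-1}(m+gi)\le g^j\,j!\,2^{m+j}.$$

So the Pauli coefficients of the $j$-th term of $W$ have $\ell_1$ norm at most $2^m(4g\tau)^j$.

We next count the Pauli strings that can occur in this term. The set $\mathcal A=\{a_1,\dots,a_j\}$ can be found by the following exploration. Start with a list of the $m$ crossing strings, and ask in turn whether each entry lies in $\mathcal A$. Whenever one does, append the strings that overlap it and are not yet listed. At most $m+gj$ questions are asked, and the answers determine $\mathcal A$. Up to a phase, the product is determined by which elements of $\mathcal A$ occur an odd number of times. Thus at most $2^{m+(g+1)j}$ Pauli strings occur.

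By Hölder's inequality, the cube roots of the moduli of their coefficients sum to at most

$$\big(2^{m+(g+1)j}\big)^{2/3}\big(2^m(4g\tau)^j\big)^{1/3}=2^m\big(4^{g+1}\cdot4g\tau\big)^{j/3}\le2^{m-j}.$$

Summing over $j$ and using subadditivity of the cube root,

$$W=\sum_Pc_PP,\qquad\sum_P|c_P|^{1/3}\le2^{m+1}.$$

*Step 2: a sum of product operators.* We have $e^{-\beta H}=(We^{-\tau H_0})^\nu$. For Pauli strings $P_1,\dots,P_\nu$, the operator $P_1e^{-\tau H_0}\cdots P_\nu e^{-\tau H_0}$ is a tensor product across the boundary of $A$. By Hölder's inequality for Schatten norms, its trace norm is at most $\operatorname{tr}e^{-\beta H_0}$. Since $\|V\|\le m$, this is at most $e^{\beta m}\operatorname{tr}e^{-\beta H}$.

Normalize, trace out the sites outside $A\cup F$, and subtract $\rho_A\otimes\rho_F$. This gives

$$\Delta:=\rho_{AF}-\rho_A\otimes\rho_F=\sum_id_i\,X_i\otimes Y_i,\qquad\|X_i\|_1,\|Y_i\|_1\le1,$$

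with

$$\sum_i|d_i|^{1/3}\le\Gamma:=1+2^{(m+1)\nu}e^{\beta m/3}.$$

*Step 3: truncation.* Order the terms so that $|d_i|$ is nonincreasing. Then $|d_i|\le\Gamma^3i^{-3}$, so the sum $\Delta_r$ of the first $r$ terms satisfies $\|\Delta-\Delta_r\|_1\le\Gamma^3r^{-2}$.

By Auerbach's lemma and the Hahn–Banach theorem, the span of $X_1,\dots,X_r$ has a basis $B_i$ with $\|B_i\|_1=1$, together with operators $O_i$ such that $\|O_i\|\le1$ and $\operatorname{tr}[O_iB_j]=\delta_{ij}$. Consequently

$$\Delta_r=\sum_iB_i\otimes\operatorname{tr}_A[(O_i\otimes I)\Delta_r].$$

Write $\alpha=\alpha_\rho(A,F)$. The sum has at most $r$ terms, each of trace norm at most $\alpha+\Gamma^3r^{-2}$. Hence

$$\|\Delta\|_1\le r\alpha+2\Gamma^3/r .$$

If $\alpha=0$, then $\Delta=0$. Otherwise take $r=\lceil\alpha^{-1/2}\rceil$. Since $\alpha\le2$, we get $\|\Delta\|_1\le(3+2\Gamma^3)\,\alpha^{1/2}$, which proves the lemma. ∎

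### C.3 Decoupling for both classes

**Proposition C.3.** *If $D\le2$, there are constants $b,C_1$ such that every $\rho\in\mathcal C$ satisfies (9).*

*Proof.* Because $D\le2$, we have $m_Q\le C\ell$. By (1),

$$\alpha_\rho(Q,F)\le K\ell^2e^{-(b-1)\ell/(2\xi)}.\tag{10}$$

For Gibbs states, Lemma C.2 bounds the left side of (9) by $e^{C\ell}K^{1/2}\ell\,e^{-(b-1)\ell/(4\xi)}$. For a large enough constant $b$, this is at most $Ce^{-\ell}$.

For ground states, we have $S(\rho_Q)\le C_0\ell$ for a constant $C_0$. This is trivial for $D=1$ and is the area law for $D=2$. Let $\Pi$ project onto the eigenvectors of $\rho_Q$ with eigenvalue at least $e^{-(C_0+1)\ell}$. Its rank is at most $e^{(C_0+1)\ell}$. By Lemma C.1 and Chebyshev's inequality,

$$\operatorname{tr}[\rho_Q(I-\Pi)]\le\frac{4m_Q}{\gamma\ell^2}\le\frac C\ell .$$

By the gentle measurement lemma, compression by $\Pi$ changes each of $\rho_{QF}$ and $\rho_Q\otimes\rho_F$ by at most $C\ell^{-1/2}$ in trace norm. The first bound in (2) now gives

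$$\|\rho_{QF}-\rho_Q\otimes\rho_F\|_1\le C\ell^{-1/2}+e^{2(C_0+1)\ell}\,\alpha_\rho(Q,F).$$

By (10), the last term is at most $Ce^{-\ell}$ for a large enough constant $b$. ∎

## D Combining decoupling with the learning of marginals

We need one property of the Wasserstein norm [10]:

$$\operatorname{tr}_SX=0\quad\Longrightarrow\quad\|X\|_{W_1}\le|S|\,\|X\|_1 .\tag{11}$$

To see it, replace the sites of $S$ one at a time by maximally mixed states. The final operator is zero, so $X$ is the sum of the $|S|$ successive differences. Each has trace norm at most $2\|X\|_1$ and vanishing partial trace over one site.

**Proposition D.1 (Product approximation).** *Let $D$ be arbitrary, let $\rho$ decouple with constants $(b,C_1)$, and let $0<\epsilon<1/2$. There is a partition of $\Lambda$ into a set $U$ and cubes $Q_1,\dots,Q_t$ of side $O(\epsilon^{-3-b^D\log b})$ such that*

$$\Big\|\rho-\frac{I_U}{2^{|U|}}\otimes\bigotimes_{i=1}^t\rho_{Q_i}\Big\|_{W_1}\le\epsilon n .$$

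*The partition depends only on $L,D,\epsilon,b,C_1$, and the implied constant only on $D,b,C_1$.*

*Proof.* Set

$$\ell_0=\lceil(2C_1/\epsilon)^2\rceil,\qquad J=\lceil b^D\log(8/\epsilon)\rceil,\qquad\ell_1=b^J\ell_0=O(\epsilon^{-2-b^D\log b}).$$

If $L<8D\ell_1/\epsilon$, take $\Lambda$ itself as the only cube. Otherwise, pack $\lfloor L/\ell_1\rfloor^D$ disjoint cubic cells of side $\ell_1$ into $\Lambda$. At most $\epsilon n/8$ sites are left over.

Now perform $J$ rounds. In each round, cut every surviving cell into $b^D$ equal subcells. Select the central subcell, and let the others survive. Every selected cube has side at least $\ell_0$. After the last round, the surviving cells contain at most $(1-b^{-D})^Jn\le\epsilon n/8$ sites. So the set $U$ of sites in no selected cube has $|U|\le\epsilon n/4$.

List the selected cubes as $Q_1,\dots,Q_t$ in order of nondecreasing side. The cube $Q_i^*$ is exactly the cell from which $Q_i$ was cut. Any $Q_j$ with $j>i$ was selected either in an earlier round, or in the same round from a different cell. In both cases it is disjoint from $Q_i^*$. Thus

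$$F_i:=Q_{i+1}\cup\dots\cup Q_t\subseteq\Lambda\setminus Q_i^* .$$

By (9) and contractivity under partial trace,

$$\|\rho_{Q_iF_i}-\rho_{Q_i}\otimes\rho_{F_i}\|_1\le C_1\ell_0^{-1/2}\le\epsilon/2 .$$

Let $F_0=\Lambda\setminus U$, and define

$$\sigma_i=\frac{I_U}{2^{|U|}}\otimes\rho_{Q_1}\otimes\dots\otimes\rho_{Q_i}\otimes\rho_{F_i},\qquad0\le i\le t .$$

The difference $\rho-\sigma_0$ has zero partial trace over $U$ and trace norm at most 2. The difference $\sigma_{i-1}-\sigma_i$ has zero partial trace over $Q_i$ and trace norm at most $\epsilon/2$. By (11),

$$\|\rho-\sigma_t\|_{W_1}\le2|U|+\frac\epsilon2\sum_i|Q_i|\le\epsilon n .\qquad∎$$

*Proof of Theorem 1.3.* By Proposition C.3, we may apply Proposition D.1 with accuracy $\epsilon/2$. The resulting partition is known to the learner, and its cubes have $\mathrm{poly}(\epsilon^{-1})$ sites.

Run Proposition B.1 on all cubes at once, with accuracy $\epsilon/4$ and failure probability $\epsilon\delta/8$ for each. This uses at most $C\epsilon^{-q'}\log(1/\delta)$ copies, for a constant $q'$ independent of $n$. Output

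$$\hat\rho=\frac{I_U}{2^{|U|}}\otimes\bigotimes_i\hat\rho_{Q_i}.$$

The expected total volume of the cubes on which learning fails is at most $\epsilon\delta n/8$. By Markov's inequality, that volume is at most $\epsilon n/8$ with probability at least $1-\delta$. This step needs no independence between cubes and no union bound over them.

On that event, replace the factors $\rho_{Q_i}$ by $\hat\rho_{Q_i}$ one at a time and apply (11):

$$\|\rho-\hat\rho\|_{W_1}\le\frac{\epsilon n}2+\sum_i|Q_i|\,\|\rho_{Q_i}-\hat\rho_{Q_i}\|_1\le\frac{\epsilon n}2+\frac{\epsilon n}4+2\cdot\frac{\epsilon n}8=\epsilon n .\qquad∎$$
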